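# UHF slicing without simplicity: KK-rigidity of nuclear C\*-algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a nondegenerate homomorphism between separable nuclear C\*-algebras which is bijective on lower semicontinuous traces, and a KK-equivalence on each ideal, becomes approximately unitarily equivalent to an isomorphism after tensoring with the Jiang–Su algebra. The ideal structure is arbitrary and the UCT is not assumed. We deduce non-simple forms of the theorem of Strung and Winter, with norm approximation by interval or circle algebras, and an abstract characterization of $\mathcal Z$-stable AF algebras.

## 1. Introduction

Let $\mathcal Q$ be the universal UHF algebra and $\mathcal Z$ the Jiang–Su algebra. Strung and Winter [SW, Theorem 9.1] consider a simple, separable, unital, locally recursive subhomogeneous algebra $A$ with finitely many extremal traces, all inducing the same state on $K_0(A)$. Under a projection lifting hypothesis, they prove that $A\otimes\mathcal Q$ is tracially approximated by interval algebras (TAI). They deduce classification up to $\mathcal Z$-stability.

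### Best previous results

The simple case is now well understood. Elliott, Gong, Lin and Niu [EGLN] classified all simple separable unital $\mathcal Z$-stable locally subhomogeneous algebras. The general classification theorem replaces local subhomogeneity by nuclearity and the UCT; see [CGSTW] for a proof and the history.

Without the UCT, Schafhauser [Sc] proved that two unital simple separable nuclear $\mathcal Z$-stable algebras are isomorphic if some unital embedding between them is invertible on KK-theory and on traces. A recent preprint of Lin [Li2] gives a weak form of tracial approximation without the UCT, again for simple algebras.

For arbitrary ideal structure, I know of two general theorems with abstract hypotheses:

- Kirchberg's classification of $\mathcal O_\infty$-stable algebras [Ga2], where there are no nontrivial traces.
- The classification of Razak–Jacelon stabilizations by the trace cone in the preprint [OA], where there is no K-theory.

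The principal non-simple results involving both traces and K-theory assume an inductive limit presentation by special building blocks [El, DG, GJL, Ro].

### New results

Write $T(A)$ for the cone of all lower semicontinuous traces $A_+\to[0,\infty]$, not necessarily densely finite.

**Theorem A.** *Let $\iota:A\to B$ be a homomorphism of separable nuclear C\*-algebras whose image contains an approximate unit of $B$. Suppose that*

- **(T)** *$\tau\mapsto\tau\circ\iota$ is a bijection $T(B)\to T(A)$;*
- **(K)** *$\iota^{-1}(I)\to I$ is a KK-equivalence for every ideal $I$ of $B$.*

*Then $\iota\otimes\mathrm{id}_{\mathcal Z}$ is approximately unitarily equivalent, by multiplier unitaries, to an isomorphism $A\otimes\mathcal Z\to B\otimes\mathcal Z$.*

The unital simple case is Schafhauser's theorem.

Call $A$ *residually UCT* if all its ideals satisfy the UCT. Every separable locally subhomogeneous algebra is nuclear and residually UCT, by [Da, Theorem 1.1] applied to its quotients. AI and AT algebras are the inductive limits of finite direct sums of matrix algebras over $C[0,1]$ and $C(\mathbb T)$, respectively.

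**Corollary B.** *Let $A$ be unital, separable, nuclear and residually UCT.*

*(a) $A\otimes\mathcal Q$ is AI if and only if it has stable rank one, $K_1(A)$ is torsion, and its scaled Cuntz semigroup $(\mathrm{Cu}(A\otimes\mathcal Q),[1])$ is isomorphic to that of a unital AI algebra.*

*(b) Let $D$ be a unital inductive limit of one-dimensional NCCW complexes with trivial $K_1$. Suppose that $A$ is $\mathcal Z$-stable, has stable rank one, $K_1(A)=0$, and $(\mathrm{Cu}(A),[1])\cong(\mathrm{Cu}(D),[1])$. Then $A\cong D\otimes\mathcal Z$.*

**Corollary C.** *Let $A$ be unital, separable, nuclear and residually UCT.*

*(a) If $A\otimes\mathcal Q$ has real rank zero and stable rank one, then it is AT.*

*(b) If $A$ is $\mathcal Z$-stable, then $A$ is AF if and only if it has real rank zero and stable rank one, $K_0(A)$ is unperforated, and $K_1(A)=0$.*

Compared with [SW], these corollaries assume no simplicity, local building blocks, projection lifting, or bound on the number of traces. Their approximations are in norm. Stable rank one cannot be dropped from Corollary C(a), even for limits of subhomogeneous algebras, as the example in [LZ, §3] shows.

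In the situation of [SW], known range and existence theorems ([Vi], [CGSTW, Corollary C]) give a homomorphism from a simple AT algebra to $A\otimes\mathcal Q$ satisfying (T) and (K). Theorem A then recovers that $A\otimes\mathcal Q$ is AT, hence TAI. The new content is the non-simple case. Theorem A needs a homomorphism as input, so it is not a classification of all non-simple algebras by invariants.

### Method and credits

Kirchberg's theorem gives the conclusion with $\mathcal O_\infty$ in place of $\mathcal Z$. The Fock space quasi-homomorphism of Cuntz and Pimsner [Pi] turns this into stable uniqueness and existence statements, in the spirit of Lin and of Dadarlat–Eilers [DE].

Traces are used to remove the stabilizing summands. We construct weak intertwiners in factors (compare [CGNN]), pass to norm estimates by convexity (compare [BCW]), and combine the intertwiners using the rectangular random matrices of Haagerup and Thorbjørnsen [HT1]. Existence uses the gluing of two cones from [TWW]. The passage from UHF algebras to $\mathcal Z$ follows an idea of Winter [Wi].

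## 2. Preliminaries

Homomorphisms are \*-homomorphisms and ideals are closed. We write $\varphi^{(n)}$ for an $n$-fold direct sum, $SA=C_0(0,1)\otimes A$, $A^\dagger$ for $A$ with a new unit adjoined, and $E_\infty=\ell^\infty(E)/c_0(E)$. Throughout, $U=M_{d^\infty}$ for some $d\ge2$, with trace $\mathrm{tr}$.

A *diagonal argument* refers to the standard fact that countably many norm conditions which can be met approximately in $E_\infty$, with uniform bounds, can be met exactly. Completely positive maps on separable nuclear algebras are lifted by the Choi–Effros theorem.

**2.1. Division.** Let $E$ be unital, separable and $\mathcal D$-stable, where $\mathcal D$ is $U$ or $\mathcal O_\infty$. Each separable unital $C\subset E_\infty$ commutes with a unital copy of $\mathcal D$, which gives an embedding $C\otimes\mathcal D\to E_\infty$. If $\mathcal D=U$ and $m$ is a power of $d$, we obtain a homomorphism $M_m(C)\to E_\infty$ with $c^{(m)}\mapsto c$. Applying it, for a large enough $C$, is called *dividing by $m$*.

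**2.2. Circular elements.** Let $\ell_i,\ell_i'$ be the creation operators of a countable orthonormal family on full Fock space. They are isometries with mutually orthogonal ranges. The elements $c_i=\ell_i+\ell_i'^*$ form a free circular family. By [HT2], the unital C\*-algebra $\mathcal S$ they generate embeds unitally in $U_\infty$.

Hence, if $E$ is unital, separable, nuclear and $U$-stable, the inclusion $E\subset E_\infty$ extends to a homomorphism $E\otimes\mathcal S\to E_\infty$. So finitely many upper norm estimates with parameters in $E$, if satisfied by elements of $E\otimes\mathcal S$, are satisfied up to arbitrarily small error by elements of $E$.

**2.3. States.** Let $C$ be unital and separable, let $\mathcal X\subset C_+$ be bounded, and let $\varepsilon>0$.

(a) *Suppose each factor state $g$ has $g(x)<\varepsilon$ for some $x\in\mathcal X$. Then for each state $f$ there are finitely many $x_i\in\mathcal X$ and central projections $z_i\in\pi_f(C)''$ with sum $1$ such that $f(\sum z_i\pi_f(x_i))<\varepsilon$.*

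Indeed, the central measure $\mu$ of $f$ is concentrated on factor states, and each Borel set $Y$ gives a central projection $z_Y$ with $f(z_Y\pi_f(x))=\int_Yg(x)\,d\mu(g)$ [Sa, §3.1]. Take a dense sequence $(x_i)$ in $\mathcal X$. Partition the factor states according to the first $i$ with $g(x_i)<\varepsilon$, and merge a tail of small measure into the first part.

(b) *If each state $f$ has $f(x)<\varepsilon$ for some $x\in\mathcal X$, then some convex combination of elements of $\mathcal X$ has norm less than $\varepsilon$.*

This follows from the Hahn–Banach theorem.

**2.4. Sorting.** Let $x:[0,1]\to M_n$ be diagonal with real affine entries, and let $x^\uparrow(t)$ be its increasing rearrangement. There are continuous unitary paths $w$ with $wxw^*$ arbitrarily close to $x^\uparrow$. If $x(0)=x^\uparrow(0)$, we can take $w(0)=1$.

Indeed, a fixed permutation sorts the entries between consecutive crossing times. Near a crossing time $t_0$, interpolate in the connected unitary group of the commutant of $x^\uparrow(t_0)$.

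**2.5. Traces.** For $\tau\in T(B)$, the closed span $I_\tau$ of the positive elements of finite trace is an ideal, and $\tau((x-\varepsilon)_+)<\infty$ for positive $x\in I_\tau$.

The traces with $2\tau=\tau$ are those that vanish on an ideal and are infinite elsewhere. Adding them corresponds to intersecting the ideals. So (T) implies that $I\mapsto\iota^{-1}(I)$ is an isomorphism of ideal lattices. In particular, $\iota$ is injective, and each ideal of $B$ is generated by its intersection with $\iota(A)$.

**Lemma 2.6.** *Let $A\subset B$ be separable, and suppose $A$ contains an approximate unit of $B$. Injectivity and surjectivity of $T(B)\to T(A)$ each pass to $A^\dagger\subset B^\dagger$. Injectivity passes to $SA\subset SB$.*

*Proof.* Choose an approximate unit $(e_n)$ in $A$ with $e_{n+1}e_n=e_n$, and let $\chi$ be the canonical character of $B^\dagger$. For $\tau\in T(B^\dagger)$ and $x\ge0$, we claim that
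$$\tau(x)=\sup_n\tau(x^{1/2}e_nx^{1/2})+\chi(x)\inf_n\tau(1-e_n).$$
If $\chi(x)=0$, this is lower semicontinuity. Otherwise, for small $\varepsilon$ and large $n$, the element $(1-e_n)^{1/2}x(1-e_n)^{1/2}$ lies between $(\chi(x)\pm\varepsilon)(1-e_n)$, and the claim follows.

Thus $\tau$ is the canonical extension of $\tau|_B$ plus a multiple of $\chi$, and that multiple is determined by $\tau|_{A^\dagger}$. The same formula holds on $A^\dagger$. This proves the first assertion.

Now let $\tau_1,\tau_2\in T(SB)$ agree on $SA$. Applying injectivity to the traces $\tau_i(f\otimes\cdot)$ shows that they agree on positive elementary tensors. Every ideal of $SB$ is the closed span of the positive elementary tensors in it, and
$$(f-\varepsilon)_+\otimes(b-\varepsilon)_+\le(f\otimes b-\varepsilon^2)_+.$$
So both ideals $I_{\tau_i}$ equal the closure of the span $\mathfrak m$ of the positive elementary tensors of finite trace.

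For $e\in\mathfrak m$, the bounded functionals $x\mapsto\tau_i(ex)$ agree on elementary tensors, hence everywhere. For positive $x\in\overline{\mathfrak m}$, choose contractions $e_n\in\mathfrak m$ with $e_nxe_n^*\to x$. Then $\tau_i(x)=\lim\tau_i(e_nxe_n^*)$, which is independent of $i$. Outside $\overline{\mathfrak m}$ both traces are infinite. ∎

## 3. Collapsible inclusions

Call a unital inclusion $A\subset B$ of separable algebras *collapsible* if, for all finite $G\subset A$, $F\subset B$ and $\varepsilon>0$, there is a unitary $u\in B$ with
$$\|[u,a]\|<\varepsilon\quad(a\in G),\qquad \operatorname{dist}(u^*bu,A)<\varepsilon\quad(b\in F).\tag{1}$$
A collapsible inclusion is approximately unitarily equivalent to an isomorphism [Rø, Proposition 2.3.5]. Conversely, if $\operatorname{Ad}u_n|_A$ converges to an isomorphism onto $B$, then $u_n^*u_m$ satisfies (1) for $m\gg n\gg1$.

**Proposition 3.1.** *If a unital inclusion $A\subset B$ of separable nuclear algebras satisfies (T) and (K), then $A\otimes\mathcal O_\infty\subset B\otimes\mathcal O_\infty$ is collapsible.*

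*Proof.* By 2.5, both algebras are tight over $X=\operatorname{Prim}B$, and the inclusion is $X$-equivariant and $X$-full. An element of $E(X)$-theory is invertible if it is invertible over every open set [DM, Theorem 3.10]. Moreover, $E(X)$ and $KK(X)$ agree on separable nuclear tight algebras [Ga1]. So the inclusion is a $KK(X)$-equivalence.

By [Ga2, Theorem G(b)], a unit-preserving $KK(X)$-equivalence between unital separable nuclear tight $\mathcal O_\infty$-stable algebras is induced by an isomorphism. By [Ga2, Theorem F], two unital $X$-full homomorphisms between such algebras with the same class are asymptotically unitarily equivalent. ∎

**Lemma 3.2.** *Let $\mathcal D$ be $U$ or $\mathcal O_\infty$, and suppose $A_1=A\otimes\mathcal D\subset B_1=B\otimes\mathcal D$ is collapsible. Then the unitary in (1) can be chosen connected to $1$ through unitaries that commute with $G$ up to $\varepsilon$.*

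*Proof.* For each separable subset $Y\subset(B_1)_\infty$, collapsibility gives a unitary $w\in(B_1)_\infty\cap A_1'$ with $w^*Yw\subset(A_1)_\infty$. Choose such a unitary $u$ for $Y=B_1$, and then $w$ for $Y=\{u\}$.

Since $w^*uw\in(A_1)_\infty$, the commutator $u'=uw^*u^*w$ still satisfies $u'^*B_1u'\subset(A_1)_\infty$. By 2.1, $u$ and $w$ lie in a unital $\mathcal Z$-stable subalgebra of $(B_1)_\infty\cap A_1'$. Such an algebra is $K_1$-injective ([Ji]; see also [CGSTW]), so $u'$ is a product of exponentials there. Lift the exponents and take a late coordinate. ∎

**Lemma 3.3.** *Let $A\subset B$ be a unital inclusion of separable algebras.*

*(a) If it is collapsible after tensoring with $\mathcal O_\infty$, then so is $(SA)^\dagger\subset(SB)^\dagger$.*

*(b) If it is collapsible after tensoring with $M_{d^\infty}$ for $d=2,3,6$, then it is collapsible after tensoring with $\mathcal Z$.*

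*Proof.* We begin with a construction. Let $A_1\subset B_1$ be as in Lemma 3.2, and let $G\subset C([0,1],A_1)$ and $F\subset C([0,1],B_1)$ be finite. Suppose that $\|f(i)-a_{f,i}\|<\varepsilon$ with $a_{f,i}\in A_1$, for $f\in F$ and $i=0,1$. Choose $\eta>0$ so that these inequalities persist for $|t-i|\le\eta$.

Apply Lemma 3.2 to the compact sets $\{g(t)\}\cup\{a_{f,i}\}$ and $\{f(t)\}$, obtaining a path $(w_s)$ with $w_0=1$. Put
$$w(t)=w_{\min(1,\,t/\eta,\,(1-t)/\eta)}.$$
Then $w(0)=w(1)=1$, $w$ commutes with $G$ up to $\varepsilon$, and every value of $w^*fw$ is within $2\varepsilon$ of $A_1$.

(a) The algebra $(SB)^\dagger\otimes\mathcal O_\infty$ consists of the paths in $B\otimes\mathcal O_\infty$ with $f(0)=f(1)\in1\otimes\mathcal O_\infty$. The construction applies directly. A partition of unity shows that $w^*fw$ is within $2\varepsilon$ of $(SA)^\dagger\otimes\mathcal O_\infty$.

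(b) By [RW, Theorem 3.4], $\mathcal Z$ is an inductive limit of copies of the algebra $Z$ of paths in $M_{2^\infty}\otimes M_{3^\infty}$ starting in the first tensor factor and ending in the second. So it suffices to treat finite sets $G\subset A\otimes Z$ and $F\subset B\otimes Z$.

Apply Lemma 3.2 with $d=2$ to the values at $0$, and with $d=3$ to the values at $1$. Run the resulting paths over short intervals at the two ends, and extend by $1$. This gives a unitary $u\in B\otimes Z$ that commutes with $G$ up to $3\varepsilon$. The endpoint values of $u^*fu$, for $f\in F$, are within $\varepsilon$ of the endpoint fibres of $A\otimes Z$.

Apply the construction to $G$ and $u^*Fu$, with $d=6$. Then $uw$ satisfies (1) with tolerance $5\varepsilon$. ∎

The point of the next lemma is that $N$ does not depend on the target algebra or on the maps.

**Lemma 3.4.** *Suppose $A\otimes\mathcal O_\infty\subset B\otimes\mathcal O_\infty$ is collapsible. For finite $G\subset A$, $F\subset B$ and $\varepsilon>0$, there is $N$ with the following properties for every unital C\*-algebra $D$.*

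*(a) If unital homomorphisms $\varphi,\psi:B\to D$ agree on $A$, then $\varphi^{(N+1)}$ and $\psi\oplus\varphi^{(N)}$ are unitarily equivalent up to $\varepsilon$ on $F$.*

*(b) Let $\theta:B\to D$ be a unital homomorphism and $p\in D$ a projection commuting with $\theta(A)$. There is a u.c.p. map from $B$ to the corner of $M_{N+1}(D)$ by $p\oplus1_N$ which is $\varepsilon$-multiplicative on $F$ and within $\varepsilon$ of $p\theta\oplus\theta^{(N)}$ on $G$.*

*Proof.* It suffices to find $N$ in the universal cases. In (a) this is the full amalgamated free product $D=B*_AB$. In (b) it is the universal algebra generated by a unital copy of $B$ and a projection commuting with $A$.

Let $\pi_0$ be the representation of $\mathcal O_\infty$ by creation operators on the full Fock space $\mathcal F$, and let $P$ be the vacuum projection. Restricting the creation operators to $(1-P)\mathcal F$ gives a second representation $\pi_1$, with $\pi_1(1)=1-P$. The difference $\pi_0-\pi_1$ has values in the compact operators $\mathcal K$. For a unitary $v\in D\otimes\mathcal O_\infty$, define unitaries
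$$v_0=(\mathrm{id}\otimes\pi_0)(v),\qquad v_1=(\mathrm{id}\otimes\pi_1)(v)+1\otimes P.$$
Then $v_0-v_1\in D\otimes\mathcal K$. Choose $u\in B\otimes\mathcal O_\infty$ satisfying (1) for $G\otimes1$, $F\otimes1$ and a small $\delta$.

(a) The unitary $v=(\psi\otimes\mathrm{id})(u)(\varphi\otimes\mathrm{id})(u)^*$ conjugates $\varphi(b)\otimes1$ to within $2\delta$ of $\psi(b)\otimes1$, for $b\in F$. Hence $W=v_1^*v_0\in1+D\otimes\mathcal K$ conjugates $\varphi(b)\otimes1$ to within $4\delta$ of
$$\psi(b)\otimes P+\varphi(b)\otimes(1-P).$$
Approximate $W$ by a unitary $W'\oplus1$ with $W'\in M_{N+1}(D)$, taking the vacuum as the first basis vector.

(b) Put $p_0=p\otimes1$, $p_1=p\otimes(1-P)$ and $q_i=u_ip_iu_i^*$. Then $q_i=(\mathrm{id}\otimes\pi_i)(u(p\otimes1)u^*)$, so $q_i$ commutes with $F$ up to $2\delta$. For a projection $r$, the symmetry
$$\Sigma(r)=\begin{pmatrix}r&1-r\\1-r&r\end{pmatrix}$$
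conjugates $r\oplus(1-r)$ to $1\oplus0$. Set
$$R=\Sigma(p_1)\big(p_0\oplus(1-p_1)\big)\Sigma(p_1)=1\oplus(p\otimes P),$$
$$W=\Sigma(q_1)(u_0\oplus u_1)\Sigma(p_1)(u_1\oplus u_1)^*.$$
Then $W\in1+M_2(D\otimes\mathcal K)$, and $W$ commutes with $G$ up to $O(\delta)$. Since $u_1\oplus u_1$ commutes with $R$,
$$WRW^*=\Sigma(q_1)\big(q_0\oplus(1-q_1)\big)\Sigma(q_1),$$
which commutes with $F$ up to $O(\delta)$.

Approximate $W$ by a unitary $W'\oplus1$ with $W'\in M_2(M_N(D))$. The corresponding part of $R$ is $R'=1_N\oplus p\oplus0_{N-1}$. The map $b\mapsto R'W'^*b^{(2N)}W'R'$ is as required. ∎

## 4. Two lemmas on factors

In this section $M$ is a factor with separable predual, and $K$ is the norm closed ideal generated by its finite projections. If $M$ is infinite, then $M/K$ is simple and purely infinite. Let $\operatorname{Tr}$ be a faithful normal trace on $M$, semifinite unless $M$ has type III. In type III it is infinite on every nonzero positive element. Let $C$ be unital, separable and nuclear.

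**Lemma 4.1.** *Let $M$ be infinite, $\psi:C\to M$ a unital homomorphism, and $\rho:C\to M$ a u.c.p. map vanishing on $\psi^{-1}(K)$. Let $r\in M$ be a finite projection. Then $\rho$ is a point-norm limit of maps $w^*\psi(\cdot)w$, where $w\in M$ is an isometry with $rw=0$.*

*Proof.* Fix a finite set $F\subset C$ and $\varepsilon>0$. The algebra $C/\psi^{-1}(K)\subset M/K$ is nuclear. So we may assume $\rho=\beta\alpha$ for u.c.p. maps $\alpha:C/\psi^{-1}(K)\to M_k$ and $\beta:M_k\to M$.

Write $M=M_k\otimes M_0$, with $M_0$ infinite. Factoring the Choi matrix gives $\beta(x)=\sum t_j^*xt_j$ with finitely many $t_j\in M$. If $s_j\in M_0$ are isometries with orthogonal ranges, then $t=\sum s_jt_j$ is an isometry with $\beta(x)=t^*xt$.

In a unital simple purely infinite algebra, every nuclear u.c.p. self-map is a point-norm limit of compressions by isometries [Rø, Proposition 6.3.3]. Apply this in $M/K$ to an Arveson extension of $\alpha$. Lifting gives a partial isometry $v\in M$ with $1-v^*v$ finite and
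$$\operatorname{dist}(v^*\psi(c)v-\alpha(c),K)<\varepsilon\qquad(c\in F).$$

Every finite projection $f\in M$ lies below a finite projection in $M_0$, namely the support of $\sum e_{ij}fe_{ji}$. So there is a finite projection $e\in M_0$ that dominates $1-v^*v$ and the support of $v^*rv$, and satisfies
$$\|(v^*\psi(c)v-\alpha(c))(1-e)\|<\varepsilon\qquad(c\in F).$$
Choose an isometry $s\in M_0$ with range $1-e$, and put $w=vst$. ∎

**Lemma 4.2.** *Let $\varphi,\psi:C\to M$ be unital homomorphisms and $J=\psi^{-1}(K)$. Suppose $\operatorname{Tr}\varphi=\operatorname{Tr}\psi$ on $J_+$. Then there are partial isometries $v_n\in M$ such that*

1. *$v_n^*v_n\to1$ strongly;*
2. *$\psi(c)v_n-v_n\varphi(c)\to0$ \*-strongly for $c\in C$;*
3. *$v_n\varphi(c)v_n^*\to\psi(c)$ weakly for $c\in J$.*

*Proof.* Let $N_\varphi,N_\psi$ be the strong closures of $\varphi(J),\psi(J)$, with units $p,q$. They may be zero, and are zero in type III. The common trace is densely finite on $J$, so both algebras are its GNS von Neumann algebra [Di, §6.6]. Hence there is a trace-preserving isomorphism $\Theta:N_\varphi\to N_\psi$ with $\Theta(p\varphi(c))=q\psi(c)$.

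Choose projections $e_n\uparrow p$ of finite trace in $N_\varphi$. Each $e_nN_\varphi e_n$ is hyperfinite, by Connes' theorem. On any of its finite-dimensional unital subalgebras, $\Theta$ is implemented by a partial isometry of $M$, because $\Theta$ preserves the trace. Taking these subalgebras large enough, we get partial isometries $u_n$ from $e_n$ to $\Theta(e_n)$ with
$$\|u_nxu_n^*-\Theta(e_nxe_n)\|_2\to0\qquad(x\in p\varphi(C)).$$
Thus $u_nxu_n^*\to\Theta(x)$ and $u_n^*\Theta(x)u_n\to x$ weakly. For $y_n=\Theta(x)u_n-u_nx$, expanding $y_n^*y_n$ and $y_ny_n^*$ shows that $y_n\to0$ \*-strongly. So the $u_n$ satisfy (2) and (3), and $u_n^*u_n\to p$.

If $M$ is finite, then $p=1$ and we are done. Otherwise, choose a state $\chi$ on $C$ vanishing on $J$, and apply Lemma 4.1 to $\rho=(1-p)\varphi+\chi(\cdot)p$. We obtain isometries $w_n$, with range orthogonal to that of $u_n$, such that $w_n^*\psi w_n\to\rho$ in the point-norm topology. Since $(1-p)\varphi$ is multiplicative, the same expansion gives
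$$\|\psi(c)w_n(1-p)-w_n(1-p)\varphi(c)\|\to0.$$
Put $v_n=u_n+w_n(1-p)$. ∎

## 5. Uniqueness

In this section $A\subset B$ is a unital inclusion of separable nuclear algebras such that $T(B)\to T(A)$ is injective. The algebra $E$ is unital, separable, nuclear and $U$-stable. The unital homomorphisms $\varphi,\psi:B\to E_\infty$ agree on $A$.

**Proposition 5.1.** *For each $n$ there is an isometry $V\in M_{n+1,n}(E_\infty)$ with $\psi^{(n+1)}(b)V=V\varphi^{(n)}(b)$ for all $b\in B$.*

*Proof.* Let $C=C^*(\varphi(B),\psi(B))$. Fix a finite set $F\subset B$ and $\varepsilon>0$. For contractions $y\in C$, put $\delta_b(y)=\psi(b)y-y\varphi(b)$ and
$$\Delta(y)=1-y^*y+\sum_{b\in F}\big(\delta_b(y)^*\delta_b(y)+\delta_b(y)\delta_b(y)^*\big).$$

For a factor state $g$ of $C$, the traces $\operatorname{Tr}\pi_g\varphi$ and $\operatorname{Tr}\pi_g\psi$ agree on $A$, hence on $B$. Lemma 4.2 and Kaplansky's density theorem give a contraction $y\in C$ with $g(\Delta(y))<\varepsilon^2$. The same holds for an arbitrary state $f$: use 2.3(a), and apply Kaplansky's theorem to the contraction $\sum z_i\pi_f(y_i)$.

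By 2.3(b), some convex combination $\sum t_i\Delta(y_i)$ has norm less than $\varepsilon^2$. Replacing $y_i$ by $t_i^{1/2}y_i$, we obtain
$$1-\varepsilon^2<\sum y_i^*y_i\le1,\qquad\sum y_iy_i^*\le1,$$
$$\Big\|\sum_i\delta_b(y_i)^*\delta_b(y_i)\Big\|<\varepsilon^2,\qquad\Big\|\sum_i\delta_b(y_i)\delta_b(y_i)^*\Big\|<\varepsilon^2\qquad(b\in F).$$
These inequalities hold in all late coordinates of suitable lifts. We work in one such coordinate, so that all the elements lie in $E$.

Using circular elements $c_{irs}$ from 2.2, define $X\in M_{n+1,n}(E\otimes\mathcal S)$ by
$$X_{rs}=(n+1)^{-1/2}\sum_iy_i\otimes c_{irs}.$$
Split $X=L+L'$ into its creation and annihilation parts. Then
$$L^*L=\Big(\sum y_i^*y_i\Big)^{(n)},\qquad L'L'^*=\frac n{n+1}\Big(\sum y_iy_i^*\Big)^{(n+1)}.$$
So $\|X\|\le2$, and $X$ is bounded below by $\sqrt{1-\varepsilon^2}-\sqrt{n/(n+1)}$. The same computation with $\delta_b(y_i)$ in place of $y_i$ gives
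$$\|\psi^{(n+1)}(b)X-X\varphi^{(n)}(b)\|<2\varepsilon\qquad(b\in F).$$

For small $\varepsilon$, we therefore have $\|4-X^*X\|\le4-\kappa$, where $\kappa>0$ depends only on $n$. Transfer these estimates to $E$ by 2.2, coordinate by coordinate. A diagonal argument gives an exact intertwiner $X\in M_{n+1,n}(E_\infty)$ with $X^*X$ invertible. Put $V=X(X^*X)^{-1/2}$. ∎

**Theorem 5.2.** *If, in addition, $A\otimes\mathcal O_\infty\subset B\otimes\mathcal O_\infty$ is collapsible, then $\varphi$ and $\psi$ are unitarily equivalent.*

*Proof.* Fix $F$ and $\varepsilon$, and take $N$ from Lemma 3.4. Let $m\ge2N+2$ be a power of $d$. Take $V$ from Proposition 5.1 with $n=m-1$. Its entries lie in $\mathcal C=E_\infty\cap\varphi(A)'$.

The projection $e=1_m-VV^*$ commutes with $\psi^{(m)}(B)$, and $1_{m-1}\oplus e\sim1_m$ over $\mathcal C$. Using this equivalence repeatedly gives $(1\oplus e)^{(m)}\sim1_{2m}$ over $\mathcal C$. Dividing by $m$, we get a partial isometry $s$ over $\mathcal C$ from $1\oplus e$ to $1_2$.

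The unital homomorphism
$$\psi'=s(\varphi\oplus e\psi^{(m)})s^*:B\to M_2(E_\infty)$$
agrees with $\varphi^{(2)}$ on $A$. Moreover, $\psi^{(m)}$ is unitarily equivalent to $\psi'\oplus\varphi^{(m-2)}$.

Apply Lemma 3.4(a) to $\varphi^{(2)}$ and $\psi'$. Since $m-2\ge2N$, the maps $\psi^{(m)}$ and $\varphi^{(m)}$ are unitarily equivalent up to $\varepsilon$ on $F$. Divide by $m$ and use a diagonal argument. ∎

## 6. Existence

In this section $A\subset B$ is a unital inclusion of separable nuclear algebras satisfying (T), and $A\otimes\mathcal O_\infty\subset B\otimes\mathcal O_\infty$ is collapsible. Put $E=A\otimes U$. Define $\alpha:A\to E_\infty$ by $\alpha(a)=a\otimes1$, and let $\mathcal C=E_\infty\cap\alpha(A)'$.

**Proposition 6.1.** *There are c.p.c. maps $\sigma_n:B\to E$ such that, with $h_n=\sigma_n(1)$, for all $a\in A$ and $b,b'\in B$,*
$$\sigma_n(b)\sigma_n(b')-h_n\sigma_n(bb')\to0,\qquad\sigma_n(a)-h_n(a\otimes1)\to0,\qquad(\mathrm{id}\otimes\mathrm{tr})(1-h_n)\to0$$
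*in norm.*

*Proof.* Fix finite $G\subset A$, $F\subset B$ and $\varepsilon>0$. Given a unital homomorphism $\pi:A\to D$, call a c.p.c. map $\sigma:B\to D$ *good* if
$$\|\sigma(b)\sigma(b')-\sigma(1)\sigma(bb')\|<\varepsilon,\qquad\|\sigma(a)-\sigma(1)\pi(a)\|<\varepsilon$$
for $b,b'\in F$ and $a\in G$. We use the following observation twice.

$(*)$ If $\sigma$ is good modulo an ideal $\mathcal J$ of $D$, then $(1-e)\sigma(\cdot)(1-e)$ is good for $e$ far enough along a quasicentral approximate unit of $\mathcal J$.

We claim that for each state $f$ of $A$ there is a good $\sigma:B\to E$ with
$$(f\otimes\mathrm{tr})(1-\sigma(1))<\varepsilon.\tag{2}$$
Write $M=\pi_f(A)''$ and $\widetilde M=M\bar\otimes\mathcal R$, where $\mathcal R=\pi_{\mathrm{tr}}(U)''$.

*Step 1: it suffices to find a good map into $\widetilde M$ satisfying (2).* The bounded sequences in $E$ that converge \*-strongly in $\widetilde M$ form a C\*-algebra. The limit map onto $\widetilde M$ is surjective, by Kaplansky's theorem. Lift the given map, apply $(*)$ to the kernel, and take a late coordinate.

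*Step 2: $M$ is a factor and $\pi_f(A)\cap K=0$.* Then $M$ is infinite. Apply Lemma 4.1 with $\psi=\pi_f$ and $\rho=s_1\pi_fs_1^*+s_2\pi_fs_2^*$, where $s_1,s_2\in M$ are Cuntz isometries. The isometries $ws_1,ws_2$ have orthogonal ranges and approximately commute with $\pi_f(A)$. So $M_\infty\cap\pi_f(A)'$ contains $\mathcal O_\infty$ unitally, and $\pi_f$ extends to a homomorphism $A\otimes\mathcal O_\infty\to M_\infty$.

The inclusion $A\otimes\mathcal O_\infty\subset B\otimes\mathcal O_\infty$ is a point-norm limit of isomorphisms. The inverse of one of them restricts to a unital homomorphism $\beta:B\to A\otimes\mathcal O_\infty$ with $\|\beta(a)-a\otimes1\|<\varepsilon$ on $G$. Compose the two homomorphisms, lift, and take a late coordinate. This gives a good unital map $B\to M$.

*Step 3: $M$ is a factor and $\pi_f(A)\cap K\ne0$.* Then $M$ is semifinite. Put $J=\pi_f^{-1}(K)$, so that $\pi_f(J)$ is strongly dense in $M$. Give $\widetilde M$ the product trace, and let $\psi=\pi_f\otimes1$. The ideal $J$ is also the preimage under $\psi$ of the corresponding ideal of $\widetilde M$.

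By (T), $\operatorname{Tr}\pi_f$ extends to some $\tau\in T(B)$, and $J\subset I_\tau$. The GNS von Neumann algebra of $\tau$ is injective and semifinite, with separable predual. By Connes' theorem it embeds in $\widetilde M$, preserving the trace. Its unit has the same trace as the unit of $\widetilde M$, finite or infinite, so the embedding can be taken unital. We obtain a unital homomorphism $\varphi:B\to\widetilde M$ with $\operatorname{Tr}\varphi=\tau$ on $(I_\tau)_+$. Let $v_n$ be given by Lemma 4.2 for $\varphi|_A$ and $\psi$.

Choose a positive contraction $a_0\in J$ with $f(a_0)>1-\varepsilon/2$. By cutting down a quasicentral approximate unit of $I_\tau$, choose a positive contraction $y\in B$ such that $\tau(y)<\infty$, $y^2\ge a_0-\varepsilon/2$, and $y$ commutes with $F\cup G$ as closely as we wish. Put
$$\sigma_n(b)=v_n\varphi(yby)v_n^*.$$

Let $\mathcal J$ be the norm closure of the ideal of sequences in $\ell^\infty(\widetilde M)$ that tend to $0$ in $\|\cdot\|_2$. Its elements tend to $0$ \*-strongly. Since $\|\varphi(y)\|_2<\infty$, Lemma 4.2 shows that $\mathcal J$ contains the sequences
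$$(1-v_n^*v_n)\varphi(y),\qquad(\psi(a)v_n-v_n\varphi(a))\varphi(y)\quad(a\in A).$$
So, modulo $\mathcal J$,
$$\sigma_n(b)\sigma_n(b')=v_n\varphi(yby^2b'y)v_n^*,\qquad\sigma_n(1)\psi(a)=v_n\varphi(y^2a)v_n^*.$$
Thus $(\sigma_n)$ is good modulo $\mathcal J$. Part (3) of Lemma 4.2 gives
$$\liminf_n(f\otimes\mathrm{tr})(\sigma_n(1))\ge f(a_0)-\varepsilon/2>1-\varepsilon.$$
Applying $(*)$ does not change this limit inferior. A late coordinate is therefore good and satisfies (2).

*Step 4: arbitrary states.* Apply 2.3(a) to
$$\mathcal X=\{(\mathrm{id}\otimes\mathrm{tr})(1-\sigma(1)):\sigma:B\to E\text{ is good}\}.$$
We get central projections $z_i\in M$ and good maps $\sigma_i$ such that $\sum(z_i\otimes1)(\pi_f\otimes\pi_{\mathrm{tr}})\sigma_i$ is good and satisfies (2). Step 1 now proves the claim.

By 2.3(b), some convex combination of elements of $\mathcal X$ has norm less than $\varepsilon$. Allowing repetitions, we may take it to be the average over good maps $\sigma_1,\dots,\sigma_m$, with $m$ a power of $d$. Their direct sum, into $A\otimes U\otimes M_m\cong A\otimes U$, is a good map $\sigma$ with $\|(\mathrm{id}\otimes\mathrm{tr})(1-\sigma(1))\|<\varepsilon$. ∎

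Fix a positive contraction $k\in U$ that is within $1/m$ of $k_m=\operatorname{diag}(0,\frac1m,\dots,\frac{m-1}m)\in M_m\subset U$ for each power $m$ of $d$. Then $k$ and $1-k$ are approximately unitarily equivalent in $U$.

**Lemma 6.2.** *For a suitable unital copy of $U$ in $\mathcal C$, there are homomorphisms*
$$\Lambda_1:C_0(0,1]\otimes B\to E_\infty,\qquad\Lambda_0:C_0[0,1)\otimes B\to E_\infty$$
*with $\Lambda_i(g\otimes a)=g(k)\alpha(a)$ for $a\in A$.*

*Proof.* Proposition 6.1 gives an order zero map $\sigma:B\to E_\infty$ with $\sigma(a)=h\alpha(a)$, where $h=\sigma(1)$. Taking adjoints shows that $h\in\mathcal C$. We first show that $x=1-h$ has arbitrarily many orthogonal copies in $\mathcal C$.

Represent $x$ by positive contractions $x_n\in A\otimes M_{m_n}$ with $(\mathrm{id}\otimes\mathrm{tr})(x_n)\to0$. With $m=m_n$, consider
$$Y_i=m^{-1/2}\sum_{r,s}1\otimes e_{rs}\otimes c_{irs}=L_i+L_i'^*\in A\otimes M_m\otimes\mathcal S,$$
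split into creation and annihilation parts. For $y\in A\otimes M_m$,
$$L_i^*yL_j=L_i'^*yL_j'=\delta_{ij}(\mathrm{id}\otimes\mathrm{tr})(y).$$
Hence $\|x_nL_i\|\to0$ and $\|x_nL_i'\|\to0$. So $Y_ix_n$ is asymptotically equal to $L_ix_n$, and it asymptotically commutes with $A$.

By 2.2, for each $r$ we obtain $z_1,\dots,z_{r-1}\in\mathcal C$ with $z_i^*z_j=\delta_{ij}x^2$ and $xz_i=0$. These are the defining relations of the cone over $M_r$. So there is a unital homomorphism
$$R_r=\{g\in C([0,1],M_r):g(0)\in\mathbb C1\}\to\mathcal C$$
sending $H(t)=\operatorname{diag}(1-t,1,\dots,1)$ to $h$. Choose a unital copy of $U$ in $\mathcal C$ commuting with $\sigma(B)$ and with the images of all the $R_r$.

The diagonal matrix $H(t)\otimes k_m$ arises from $1_r\otimes k_m$ by lowering $m$ of its $rm$ entries, keeping them nonnegative. Their increasing rearrangements therefore differ by at most $1/r+1/m$. By 2.4, a unitary of $R_r\otimes M_m$ conjugates $H\otimes k_m$ to within $2/r+1/m$ of $1\otimes k_m$. Letting $r,m\to\infty$, a diagonal argument shows that $hk$, $k$ and $1-k$ are unitarily equivalent in $\mathcal C$.

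The order zero map $b\mapsto k\sigma(b)$ corresponds to a homomorphism on $C_0(0,1]\otimes B$ [WZ]. This homomorphism sends $g\otimes a$ to $g(hk)\alpha(a)$. Conjugating $hk$ to $k$ gives $\Lambda_1$. Conjugating $hk$ to $1-k$ and reversing the interval gives $\Lambda_0$. ∎

**Theorem 6.3.** *The map $\alpha$ extends to a unital homomorphism $B\to E_\infty$.*

*Proof.* By Lemmas 2.6 and 3.3(a), Theorem 5.2 applies to $(SA)^\dagger\subset(SB)^\dagger$. So there is a unitary $v\in E_\infty$ with $\operatorname{Ad}v\circ\Lambda_0=\Lambda_1$ on $SB$. Put $g(t)=\sqrt{t(1-t)}$ and
$$\theta(b)=\begin{pmatrix}\Lambda_1(t\otimes b)&\Lambda_1(g\otimes b)v\\ v^*\Lambda_1(g\otimes b)&\Lambda_0((1-t)\otimes b)\end{pmatrix}.$$
Direct multiplication shows that $\theta:B\to M_2(E_\infty)$ is a homomorphism.

The unitary $v$ commutes with $f(k)\alpha(a)$ for all $f\in C_0(0,1)$ and $a\in A$. Hence $y=g(k)v$ lies in $\mathcal C$, is normal, commutes with $k$, and satisfies $y^*y=k(1-k)$. For $a\in A$,
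$$\theta(a)=q\,\alpha^{(2)}(a),\qquad q=\begin{pmatrix}k&y\\y^*&1-k\end{pmatrix}.$$
Thus $q$ is the image of the Bott projection under a unital homomorphism $C(S^2)\to\mathcal C$. It remains to correct this twist.

Fix $G,F,\varepsilon$, take $N$ from Lemma 3.4, and let $m>2N$ be a power of $d$. Complex vector bundles over $S^2$ are classified by rank and degree, and every line bundle embeds in every bundle of rank two. So there is a projection $p\le q^{(2)}$ over $\mathcal C$ such that
$$p\oplus q^{(m-1)}\sim1_m\quad\text{over }\mathcal C.$$

Apply Lemma 3.4(b) to $p$ and to $\theta^{(2)}$, regarded as a unital map into the corner by $q^{(2)}$. Add $m-1-2N$ copies of $\theta$, and conjugate by a partial isometry over $\mathcal C$ implementing the equivalence above. We obtain a u.c.p. map $B\to M_m(E_\infty)$ which is $\varepsilon$-multiplicative on $F$ and within $\varepsilon$ of $\alpha^{(m)}$ on $G$. Divide by $m$ and use a diagonal argument. ∎

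## 7. Proof of Theorem A

By 2.5 we may regard $\iota$ as an inclusion. Suppose first that it is unital. Proposition 3.1 allows us to use Sections 5 and 6.

Theorem 6.3 gives a homomorphism $\psi:B\to(A\otimes U)_\infty$ with $\psi(a)=a\otimes1$. Apply Theorem 5.2, with $E=B\otimes U$, to $\psi$ and $b\mapsto b\otimes1$. We obtain a unitary $u\in(B\otimes U)_\infty$ with
$$u^*(b\otimes1)u=\psi(b)\in(A\otimes U)_\infty.$$
In particular, $u$ commutes with $A\otimes1$.

Factor $U=M_m\otimes U$ with $m$ large. Given finite subsets of $A\otimes U$ and $B\otimes U$ are then approximately contained in $A\otimes M_m\otimes1$ and $B\otimes M_m\otimes1$. A late coordinate of a unitary lift of $u$, placed in the first and third tensor factors, satisfies (1). So $A\otimes U\subset B\otimes U$ is collapsible for every $d$. By Lemma 3.3(b), so is $A\otimes\mathcal Z\subset B\otimes\mathcal Z$. This proves the unital case.

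In general, $A^\dagger\subset B^\dagger$ satisfies (T) by Lemma 2.6. To check (K), let $J$ be an ideal of $B^\dagger$ not contained in $B$. By 2.5, $J\cap A^\dagger$ is not contained in $A$. So $J\cap A^\dagger\to J$ is a map of extensions of $\mathbb C$ which restricts to the KK-equivalence $J\cap A\to J\cap B$. It is a KK-equivalence by the five lemma.

The unital case now gives an isomorphism $A^\dagger\otimes\mathcal Z\to B^\dagger\otimes\mathcal Z$ that is approximately unitarily equivalent to the inclusion. Approximately unitarily equivalent maps give the same preimages of ideals. So this isomorphism carries $A\otimes\mathcal Z$ onto $B\otimes\mathcal Z$. ∎

## 8. Proofs of the corollaries

We use two facts. First, for a nuclear algebra, $T(\cdot)$ is naturally the cone of functionals on the Cuntz semigroup, by [ERS, Theorem 4.4] and the Haagerup–Kirchberg theorem that its lower semicontinuous 2-quasitraces are traces. So a homomorphism inducing an isomorphism on $\mathrm{Cu}$ satisfies (T). Second, between residually UCT algebras, (K) holds once the map is an isomorphism on the K-theory of each ideal.

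### Proof of Corollary B

(b) By Robert's theorem [Ro, Theorems 1.0.1 and 3.2.2], every unit-preserving $\mathrm{Cu}$-morphism from $\mathrm{Cu}(D)$ to the Cuntz semigroup of a unital algebra of stable rank one lifts to a unital homomorphism. Let $\iota:D\to A$ lift the given isomorphism. It satisfies (T).

Let $I$ be an ideal of $A$ and $J=\iota^{-1}(I)$. Since $\mathrm{Cu}$ preserves quotients [CRS], $\iota$ induces an isomorphism $\mathrm{Cu}(D/J)\cong\mathrm{Cu}(A/I)$. Both quotients are unital and have stable rank one, so the compact elements are the classes of projections [CEI]. Hence $K_0(D/J)\to K_0(A/I)$ is an isomorphism.

In stable rank one, quotient maps are surjective on $K_1$. So $K_1(D/J)=K_1(A/I)=0$. These statements include the case $I=0$, and the five lemma gives $K_*(J)\cong K_*(I)$. Theorem A yields $D\otimes\mathcal Z\cong A\otimes\mathcal Z\cong A$.

(a) The conditions are clearly necessary. Conversely, (b) gives $A\otimes\mathcal Q\cong D\otimes\mathcal Z$ with $D$ an AI algebra. Tensoring with $\mathcal Q$ gives $A\otimes\mathcal Q\cong D\otimes\mathcal Q$, which is AI. ∎

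### Proof of Corollary C

Let $B$ be unital and separable, with real rank zero and stable rank one. Give $K_*(B)$ Elliott's order: the positive elements are the pairs $([p],[u])$ with $u$ a unitary in the corner by $p$. This ordered group has the Riesz decomposition property [El, §3].

The K-groups of each ideal of $B$ inject into $K_*(B)$ and can be read off from the order. Also, $\mathrm{Cu}(B)$ is determined by the ordered group $K_0(B)$ [CEI]. So a unital homomorphism between two nuclear, residually UCT algebras of this kind satisfies (T) and (K) as soon as it induces an order isomorphism on $K_*$.

**(b)** Necessity is clear. Conversely, $K_0(A)$ is a dimension group. By the Effros–Handelman–Shen theorem and cancellation, there are a unital AF algebra $D$ and a unital homomorphism $D\to A$ inducing an order isomorphism on $K_*$. Theorem A gives $A\cong D\otimes\mathcal Z$.

No quotient of $A$ has a minimal nonzero projection, since $A$ is $\mathcal Z$-stable and has real rank zero. The same therefore holds for $D$, so no quotient of $D$ has a nonzero abelian projection. Hence $D$ is approximately divisible [BKR, §4], and so $\mathcal Z$-stable [TW]. Thus $A\cong D$.

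**(a)** Put $B=A\otimes\mathcal Q$. We construct an AT algebra $D$ of real rank zero and a unital homomorphism $D\to B$ inducing an order isomorphism on $K_*$. Theorem A then gives $B\cong D\otimes\mathcal Q$, which is AT.

We need a standard fact. Let $\Omega_m$ be the diagonal matrix of the $m$-th roots of unity.

*For each $\eta>0$ there is $m_0$ such that, if $m\ge m_0$ and unitaries $u,u'$ in a unital C\*-algebra are joined by a path of length at most $4$, then $u\oplus\Omega_m$ and $u'\oplus\Omega_m$ are unitarily equivalent up to $\eta$.*

In $C(\mathbb T,M_2)$, the unitary $z\oplus\bar z$ is approximately unitarily equivalent to $\operatorname{diag}(e^{it},e^{-it})$, where $t=|\arg z|\in[0,\pi]$. Sorting arguments by 2.4 shows that $z\oplus\bar z\oplus\Omega_{m-2}$ is unitarily equivalent to $\Omega_m$ up to $O(1/m)$.

Now choose $u=u_0,\dots,u_l=u'$ with steps less than $\eta/2$, where $l$ depends only on $\eta$. Put $w=\bigoplus_{j\ge1}u_j$ and $w'=\bigoplus_{j<l}u_j$. Up to $O(l/m)$, we may replace $\Omega_m$ by $w\oplus w^*\oplus\Omega_{m-2l}$, or by the same expression in $w'$. Finally, $u\oplus w\oplus w^*$ and $u'\oplus w'\oplus w'^*$ agree up to a permutation and an error $\eta/2$. This proves the fact.

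The group $K_*(B)$ is an unperforated ordered rational vector space with the Riesz property. By [El, §8], it is a unital inductive limit of groups $K_*(C_n)$, where each $C_n$ is a finite direct sum of matrix algebras over $C(\mathbb T)$. Tensoring the later stages with matrix algebras does not change this limit. So we can make the nonzero multiplicities at each step as large as we like.

Realize the connecting maps by unital homomorphisms $\chi_n:C_n\to C_{n+1}$ whose nonzero partial maps have the form
$$f\mapsto\operatorname{diag}\big(f(z^s),f(\omega),\dots,f(\omega^m)\big),\qquad\omega=e^{2\pi i/m}.$$
If the multiplicities grow fast enough, the system has small eigenvalue variation. Its limit $D$ then has real rank zero [BBEK].

By cancellation and the definition of the order, there are unital homomorphisms $\gamma_n:C_n\to B$ inducing the canonical maps on $K_*$. After a unitary conjugation, $\gamma_{n+1}$ and $\gamma_{n+2}\chi_{n+1}$ agree on constant functions. On each summand they are then determined by unitaries $u,u'$ in a corner of $B$, with the same $K_1$-class in that corner.

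By stable rank one and Lin's theorem [Li1] that exponential length is at most $\pi$ in real rank zero, $u^s$ and $u'^s$ are joined by a path of length at most $4$, for every $s$. The fact above now shows that $\gamma_{n+1}\chi_n$ and $\gamma_{n+2}\chi_{n+1}\chi_n$ are unitarily equivalent up to $2^{-n}$ on any prescribed finite subset of $C_n$, provided the multiplicities of $\chi_n$ are large enough.

Choose the finite sets and multiplicities inductively. A one-sided approximate intertwining gives the required homomorphism $D\to B$. ∎
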